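# From GL(3, Q_p) to Gal(Q̄_p/Q_p): the adjoint representation

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $p\ge5$ be a prime number, $k$ an algebraic closure of $\mathbf F_p$, $\mathrm{Gal}$ the absolute Galois group of $\mathbf Q_p$, and $G=GL(3,\mathbf Q_p)$. Representations are smooth with coefficients in $k$, unless otherwise stated.

Colmez's functor [Co] passes from $GL(2,\mathbf Q_p)$ to $\mathrm{Gal}$ by way of $(\varphi,\Gamma)$-modules. Vignéras [Vi] extended it to $GL(2)$ over a $p$-adic field, and Schneider and Vignéras [SV] to split groups. Breuil [Br] gave a version $\pi\mapsto\mathbb V(\pi)$, recalled in §4, which is defined on all smooth representations of $GL(n)$.

The main question is what these functors produce from the representations found in cohomology. Following Breuil, [Vi] suggests a tensor induction. The precise conjecture is in [BHHMS1, §2.1]: on a Hecke eigenspace with local Galois representation $\bar\rho$, the functor should give, up to twist and multiplicity, the tensor induction of
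$$\bar\rho\otimes\Lambda^2\bar\rho\otimes\dots\otimes\Lambda^{n-1}\bar\rho .$$
It is proved there for $n=2$, over an unramified field and for generic $\bar\rho$. For $n\ge3$, principal series are understood [Br], and there are conditional finiteness results [JZ]. To my knowledge, when $\bar\rho$ is irreducible, $\mathbb V$ of an eigenspace has not been computed, nor shown to be non-zero.

For $G$ the conjecture predicts a twist of $\mathrm{ad}\,\bar\rho$, of dimension 9. We compute the functor on the cohomology of compact Picard surfaces and find a representation of dimension 8.

Let $F$ be a CM field containing an imaginary quadratic field, in which $p$ splits completely. Take a central division algebra of degree 3 over $F$, split above $p$, with an involution of the second kind of signature $(1,2)$ at one real place and $(0,3)$ at the others. Let $\mathbf G$ be its unitary similitude group. The Shimura varieties $\mathrm{Sh}_K$ are smooth projective surfaces over $F$ [HT]. Fix a place $v\mid p$ of $F$ and write $\mathbf G(\mathbf Q_p)=G\times G'$, where $G$ is the factor at $v$. Fix a neat level $K^p$ and put
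$$H^i=\varinjlim_{K_p}H^i(\mathrm{Sh}_{K_pK^p,\bar F},k).$$
Our Hecke algebra is generated by the spherical operators at almost all places and by the centre of $\mathbf G(\mathbf Q_p)$. Let $\mathfrak m$ be a maximal ideal with $H^2_{\mathfrak m}\neq0$. The Hecke algebra acts on $H^2_{\mathfrak m}$ through a complete noetherian local $k$-algebra $\mathbb T$. We assume:

- **(H1)** $H^i(\mathrm{Sh}_{K_pK^p,\bar F},k)_{\mathfrak m}=0$ for $i\ne2$ and all $K_p$.
- **(H2)** $H^2_{\mathfrak m}\simeq r\otimes_{\mathbb T}\Pi$, where $r:\mathrm{Gal}_F\to GL(3,\mathbb T)$ is the Galois representation attached to $\mathbb T$, and $\Pi$ is a representation of $\mathbf G(\mathbf Q_p)$.
- **(H3)** The restriction $\bar\rho$ of $r\bmod\mathfrak m$ to the decomposition group at $v$ is irreducible.

The first two are the usual hypotheses. (H1) holds when $r\bmod\mathfrak m$ is decomposed generic [CS, Theorem 1.1]. Given (H1) and (H3), condition (H2) follows by [Sc2, §5] from semisimplicity of the Galois action in characteristic zero, hence from multiplicity one.

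For an open pro-$p$ subgroup $K'\subset G'$, the eigenspace $\pi=\Pi[\mathfrak m]^{K'}$ is an admissible representation of $G$. Here is the main theorem.

**Theorem 1.** *There are a character $\eta$ of $\mathrm{Gal}$ and a non-zero $k$-vector space $M$ such that*
$$\mathbb V(\pi)\simeq \mathrm{ad}^0(\bar\rho)\otimes\eta\otimes M .$$
*In particular $\mathbb V(\pi)\ne0$, and $\mathbb V(\pi)$ is not a finite direct sum of copies of a twist of $\bar\rho\otimes\Lambda^2\bar\rho$.*

The conjecture of [BHHMS1] is formulated for definite unitary groups. Theorem 1 shows that its counterpart for Picard surfaces is false. So either the conjecture fails for $n=3$, or the two kinds of cohomology realise different representations of $G$. We do not prove that $M$ is finite-dimensional.

The proof rests on a technical theorem. Let $B=\mathrm{Div}^1$ be the space of degree one divisors on the Fargues–Fontaine curve. In §3 we attach to $\pi$ a *Whittaker sheaf* $\mathcal W(\pi)$ on $B\times B$, with one variable for each simple root. Its restriction to the diagonal $\Delta$ computes $\mathbb V(\pi)$. A representation of $\mathrm{Gal}$ defines a local system on $B$, and $\mathcal Q$ denotes the sheaf $\mathcal O/\mathcal O^{++}$.

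**Theorem 2.** *There are a twist $\bar V$ of $\bar\rho$, a character $\delta$ and a non-zero vector space $M$ such that, with $\bar V'=\bar V^\vee\otimes\delta$, there is an exact sequence*
$$0\to\mathcal W(\pi)\to(\bar V\boxtimes\bar V')\otimes M\otimes\mathcal Q\to\Delta_*(\delta\otimes M\otimes\mathcal Q)\to0 ,$$
*where the last map is the trace pairing.*

Thus the predicted tensor product is correct away from the diagonal, and one dimension is lost on the diagonal. This is the pattern of Shintani's formula [Sh]: the spherical Whittaker function at $\mathrm{diag}(p^2,p,1)$ is given by the character of highest weight $(2,1,0)$, which is not the product of the two fundamental characters. It suggests that for $GL(n)$ the conjecture should use the representation of highest weight $(n-1,\dots,1,0)$, of dimension $2^{n(n-1)/2}$. We do not prove this.

The method adapts the Whittaker sheaves of Drinfeld, Laumon and Frenkel–Gaitsgory–Vilonen (see [FGV]) to the Fargues–Fontaine curve [FS], with the $p$-torsion coefficients of Mann [Ma]. For $GL(2)$, the description of such functors by sheaves on spaces of divisors comes from [BHHMS2] and [BHKMSS]. Lemma 5 is a form of the Fourier theory on Igusa varieties used by Howe [Ho]. The main global inputs are the Igusa stack [DHKZ] and a vanishing theorem of Caraiani, Gulotta and Johansson [CGJ].

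## 2. Torsion sheaves

We use the v-topology on perfectoid spaces over $k$ [Sc3]. A geometric point is $\mathrm{Spa}(C,O_C)$ with $C$ algebraically closed. Let $\mathcal O^{++}\subset\mathcal O^+$ be the sheaf of topologically nilpotent functions, and $\mathcal Q=\mathcal O/\mathcal O^{++}$.

**Definition 1.** A *torsion sheaf* on a small v-stack is a sheaf of $\mathcal O^+$-modules whose restriction to each strictly totally disconnected $S=\mathrm{Spa}(A,A^+)$ is $M\otimes_{A^+}\mathcal O^+$, for an $A^+$-module $M$ with $A\otimes M=0$ and $A^{\circ\circ}\otimes M=M$.

These are the discrete almost modules of [Ma], normalised so that almost isomorphisms become isomorphisms. We use the following standard properties, which come from [Sc3, 7.23 and 8.8].

- Torsion sheaves form an abelian category, stable under filtered colimits and satisfying v-descent.
- Exactness is tested on geometric fibres. A section which vanishes at a geometric point vanishes near it.
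- Higher direct images under quasi-compact quasi-separated maps preserve torsion sheaves, and commute with base change and filtered colimits.

All closed subspaces below are stable under generalisation. So extension by zero $\mathcal G\mapsto\mathcal G_U$ from a locally closed subspace $U$ preserves torsion sheaves. For a partially proper space $Y$, we put $R\Gamma_c(Y,\mathcal G)=\varinjlim_U R\Gamma(Y,\mathcal G_U)$, over the relatively compact partially proper open subspaces $U$.

**Lemma 1.** *Let $S_i=\mathrm{Spa}(A_i,A_i^+)$, $i=1,2$, be affinoid perfectoid over a perfect field $\kappa$, and let $\Lambda=A_1^+\otimes_\kappa A_2^+$. Let $M$ be a $\Lambda$-module of finite flat dimension, with $A_i\otimes M=0$ and $A_i^{\circ\circ}\otimes M=M$ for both $i$. Then*
$$R\Gamma_c(S_1\times_\kappa S_2,\ M\otimes^L_\Lambda\mathcal O^{++})=M .$$

*Proof.* Choose pseudo-uniformisers $X\in A_1$ and $Y\in A_2$. The ring $\Lambda$ is flat over $P=\kappa[X^{1/p^\infty},Y^{1/p^\infty}]$. Consider the space of homomorphisms $\Lambda\to A^+$ under which $X,Y$ are topologically nilpotent and generate the unit ideal of $A$. It is the union of the affinoids $|Y|\le|X|$ and $|X|\le|Y|$, and $S_1\times S_2$ is its open part $XY\ne0$. Our complex vanishes where $XY=0$, because $A_i^{\circ\circ}\otimes M=M$. So the left side is the Čech complex of this covering.

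Let $\mathfrak n_{12}$ be the span of the monomials $X^\alpha Y^\beta$ with $\alpha+\beta>0$. Let $\mathfrak n_1$, $\mathfrak n_2$, $\mathfrak n$ be the subspaces defined by $\beta\ge0$, by $\alpha\ge0$, and by both conditions. The sections of $\mathcal O^{++}$ on the two affinoids and on their intersection are the completions of $\Lambda\otimes_P\mathfrak n_1$, $\Lambda\otimes_P\mathfrak n_2$ and $\Lambda\otimes_P\mathfrak n_{12}$. Since $M$ is torsion, the completions can be ignored. Finally,
$$0\to\mathfrak n\to\mathfrak n_1\oplus\mathfrak n_2\to\mathfrak n_{12}\to0$$
is exact, and $M\otimes_P^L\mathfrak n=M$. ∎

**Lemma 2.** *The functor $M\mapsto M\otimes_k\mathcal Q$ is an equivalence from $k$-vector spaces to torsion sheaves on $\mathrm{Spd}\,k$.*

*Proof.* Locally, $\mathcal Hom(\mathcal Q,M\otimes\mathcal Q)$ is the completion of $M\otimes\mathcal O^\circ$. The global functions on $\mathrm{Spd}\,k$ are constant, so the functor is fully faithful.

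Let $\mathcal M$ be a torsion sheaf. Fix a geometric point $\mathrm{Spa}\,C$, and let $S$ be strictly totally disconnected. Apply Lemma 1 to the modules
$$\mathcal M(S)\otimes_k\mathcal Q(C)\qquad\text{and}\qquad\mathcal Q(S)\otimes_k\mathcal M(C).$$
On $S\times\mathrm{Spa}\,C$, both give the complex $\mathcal M\otimes^L\mathcal Q=\mathcal M[1]$. They are therefore isomorphic, naturally in $S$. Hence $\mathcal M$ is a direct summand of $\mathcal M(C)\otimes_k\mathcal Q$, and full faithfulness concludes. ∎

A *punctured curve* over a small v-stack $S$ is the complement $U\subset B\times S$ of the graphs of finitely many maps $S\to B$. A torsion sheaf $M$ on $S$, with an action of a finite quotient of $\mathrm{Gal}$, defines by twisting a sheaf $\underline M$ on $U$.

**Lemma 3.** *1) The functor $M\mapsto\underline M$ is fully faithful.*

*2) A morphism from a torsion sheaf on $U$ to $\underline M$ which vanishes on a smaller punctured curve is zero.*

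*Proof.* 1) By finite Galois descent, we may replace $\mathbf Q_p$ by a finite extension $L$, and $B$ by the corresponding space $B_L$, and assume the action trivial. We must show that a section $f$ of $M$ on $U$ comes from $S$. Since $U\to S$ has sections v-locally, it suffices to take $S=\mathrm{Spa}\,C$ and to show that the value $f(y)\in M$ does not depend on $y\in U(C)$.

Let $\mathbf F_q$ be the residue field of $L$. The space $\tilde B=(\mathrm{Spd}\,\mathbf C_p\times_{\mathbf F_q}S)/\varphi^{\mathbf Z}$ is a $\mathrm{Gal}_L$-torsor over $B_L\times S$. By Lemma 1,
$$R\Gamma_c(\mathrm{Spd}\,\mathbf C_p\times_{\mathbf F_q}S,M)=M\otimes_{\mathbf F_q}\mathcal Q(\mathbf C_p^\flat)[-1],$$
and $R\Gamma(\tilde B,M)$ is the cone of $\varphi-1$ on this complex. On $\mathcal Q(\mathbf C_p^\flat)$, the map $\varphi-1$ is surjective with kernel $\mathbf F_q$. So $R\Gamma(\tilde B,M)$ lies in degree 0, and $\mathrm{Gal}_L$ acts trivially on it. If $c$ generates $H^2(\mathrm{Gal}_L,\mu_p)$, it follows that $m\mapsto mc$ is an injection
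$$M\to H^2(B_L\times S,M(1))=H^2_c(U,M(1)).$$
The equality holds because the punctures have no higher cohomology.

The space $B_L\times S$ has the same étale site as the Fargues–Fontaine curve. There, $c$ is the obstruction class of the projective bundle of $\mathcal O(1/p)$, up to a unit. This bundle is trivial outside any classical point $y$, so $c$ vanishes outside $y$. Consequently $c$ comes from a class with compact support in an arbitrarily small neighbourhood of $y$. Near $y$, the section $f$ equals the constant $f(y)$. Hence $f\cup c=f(y)c$ in $H^2_c(U,M(1))$, and $f(y)$ is independent of $y$.

2) We may assume that $S=\mathrm{Spa}\,C$ and that the action is trivial. Let $y\in U(C)$. A vector in the fibre of the source at $y$ lifts to a section over a strictly totally disconnected space, whose map to $U$ is open [Sc3, 7.18]. Near a point above $y$, the image of this section equals a constant $m\in M$. That neighbourhood meets the smaller punctured curve, so $m=0$. ∎

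We apply Lemma 3 to sheaves of $\mathfrak m$-power torsion $\mathbb T$-modules by passing to the $\mathfrak m^n$-torsion. Let $V$ be a finite free $\mathbb T$-module with a continuous action of $\mathrm{Gal}$ and irreducible reduction. The equivariant $\mathbb T$-linear maps $V\otimes_{\mathbb T}M\to V\otimes_{\mathbb T}M'$ then come uniquely from maps $M\to M'$. A sheaf on $U$ is *of type $V$* if it is attached to $V\otimes_{\mathbb T}M$, for a sheaf $M$ on $S$.

**Lemma 4.** *Let $\mathcal G$ be a sheaf on $U$. Suppose that, v-locally on $S$ and for each section $y$ of $U$, a finite sum of copies of $\mathcal G$ is of type $V$ on $U-y$. Then $\mathcal G$ is of type $V$.*

*Proof.* By Lemma 3, a direct summand of a sheaf of type $V$ is of type $V$. So $\mathcal G$ is of type $V$ on $U-y$. Take two disjoint sections $y,y'$. By Lemma 3 on $U-y-y'$, the two descriptions glue. They descend to $S$ because $M=\mathcal Hom_U(V,\mathcal G)$ is canonical. ∎

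## 3. Unipotent groups and Whittaker sheaves

Let $N$ be a unipotent $p$-adic group, exhausted by compact open subgroups $N_j$. For a complex $M$ of smooth representations put
$$R\Gamma_c(N,M)=\varinjlim_j R\Gamma(N_j,M),$$
the transition maps being corestrictions. This construction is transitive for closed normal subgroups, and $N$ acts trivially on the result. The functor $H^0_c$ is left exact. We write $\mathfrak o(N)$ for the line $H_c^{\dim N}(N,k)$.

Let $R=k[[X^{1/p^\infty}]]$, where $1+X$ is the element $1$ of $\mathbf Q_p$, and let $\mathfrak m_R$ be its maximal ideal. A smooth representation $M$ of $\mathbf Q_p$ is a torsion $R$-module. The complex $R\Gamma(p^{-j}\mathbf Z_p,M)$ is $X^{1/p^j}:M\to M$. Passing to the limit gives
$$R\Gamma_c(\mathbf Q_p,M)=M\otimes^L_Rk\,[-1]\otimes\mathfrak o(\mathbf Q_p).\tag{1}$$

For a vector bundle $\mathcal E$ on the Fargues–Fontaine curve, $BC(\mathcal E)$ denotes its sheaf of sections. Put $\omega=\mathcal O(1)$, and let $e:BC(\omega)\simeq1+\mathcal O^{++}$ be the usual isomorphism [FS, II.2]. Then
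$$Z=BC(\omega)-0=\mathrm{Spa}\,R[1/X],\qquad B=Z/\mathbf Q_p^\times .$$
The points of $Z$ are the non-trivial characters $a\mapsto e(as)$ of $\mathbf Q_p$.

**Lemma 5.** *Let $\mathcal V$ be a torsion sheaf on $S$ with a linear action of $\mathcal H=BC(\omega)^m$. Let $\mathcal H^\vee\simeq\mathbf Q_p^m$ be the group of characters $h\mapsto e(\sum a_ih_i)$.*

*1) $\mathcal V$ is the space of compactly supported sections of a sheaf on $\mathcal H^\vee$, and $\mathcal H$ acts on the stalk $\mathcal V_\lambda$ by $\lambda$.*

*2) Let $N=\prod\mathbf Q_pt_i\subset\mathcal H$ with $t_i\in Z(S)$, and let $\chi:N\to1+\mathcal O^{++}$ be a continuous character. If $\chi=\lambda^{-1}|_N$ with $\lambda\in\mathcal H^\vee$, then*
$$R\Gamma_c(N,\mathcal V\otimes\chi)=\mathcal V_\lambda\otimes\mathfrak o(N)[-m].$$
*At a geometric point where $\chi$ is not of this form, the complex is zero.*

*Proof.* We write the proof for $m=1$; the general case is the same with $m$ variables.

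1) Let $S=\mathrm{Spa}(A,A^+)$ be strictly totally disconnected, with pseudo-uniformiser $\varpi$, and write $\mathcal H=\{1+T\}$. On the subgroup $|T|\le|\varpi|^u$, the orbit map of $w\in\mathcal V(S)$ is a finite sum $\sum_\alpha c^u_\alpha(w)(T/\varpi^u)^\alpha$.

Fix $j$. Write $w=\varpi^\epsilon w'$ and take $u\le\epsilon/p^j$. The elements $\varpi^{\epsilon-u\alpha}c^u_\alpha(w')$, for $\alpha<p^j$, do not depend on the choices, since $\mathcal V(S)=A^{\circ\circ}\otimes\mathcal V(S)$. They define a coaction of the Hopf algebra
$$k[T^{1/p^\infty}]/(T^{p^j})=k[\mathbf Q_p/p^j\mathbf Z_p],$$
that is, a grading by $\mathbf Q_p/p^j\mathbf Z_p$. These gradings refine one another and define the required sheaf on $\mathbf Q_p$. For a fixed $h\in\mathcal H(S)$, a fixed torsion exponent and $j$ large, $h$ acts on the part of degree $a$ by $e(ah)$.

2) Taking stalks is exact, commutes with $R\Gamma_c(N,-)$, and detects vanishing. The group $N$ acts on $\mathcal V_\lambda\otimes\chi$ by the character $\lambda\chi$. At a geometric point where $\lambda\chi\ne1$, formula (1) identifies the complex, up to shift, with the derived tensor product of $\mathcal V_\lambda$ with the residue field of $O_C$. This is zero. At most one $\lambda$ satisfies $\lambda\chi=1$, and it contributes $\mathcal V_\lambda\otimes\mathfrak o(N)[-1]$. ∎

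**Lemma 6.** *Let $M$ be a torsion sheaf on $\mathrm{Spa}\,C$ with a smooth action of $\mathbf Q_p$. Suppose that $R\Gamma_c(\mathbf Q_p,M\otimes\chi)=0$ for every non-trivial character $\chi$, over every extension of $C$. Then the action is trivial.*

*Proof.* The $R\otimes_k O_C$-module $\mathfrak m_R\otimes_RM$ has flat dimension at most 2. By (1), the associated complex on $Z\times\mathrm{Spa}\,C$ has zero fibres. Lemma 1 gives $\mathfrak m_R\otimes_RM=0$. ∎

From now on, $N$ is the upper unipotent subgroup of $G$, with root groups $N_{12},N_{23},N_{13}$. Put $N^r=N_{12}N_{13}$ and $N^c=N_{13}N_{23}$. To $(x_1,x_2)\in B^2$ we attach the line bundles of degree zero
$$L_1=\omega^2(-x_1-x_2),\qquad L_2=\omega(-x_2),\qquad L_3=\mathcal O .$$
Sections $s_1,s_2\in Z$ with divisors $x_1,x_2$ trivialise $E_0=L_1\oplus L_2\oplus L_3$. They identify $N$ with the group of unipotent automorphisms of $E_0$. This group has the canonical character
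$$\chi(n)=e(n_{12}s_1+n_{23}s_2).$$
Rescaling $s_i$ by $a_i\in\mathbf Q_p^\times$ changes the trivialisation by $\mathrm{diag}(a_1a_2,a_2,1)$.

**Definition 2.** The *Whittaker sheaf* $\mathcal W(\sigma)$ of a representation $\sigma$ of $G$ is the torsion sheaf on $B^2$ obtained by descending $H^0_c(N,\sigma\otimes\mathcal Q\otimes\chi)$ from $Z^2$.

The functor $\mathcal W$ is left exact. It commutes with taking $\mathfrak m$-torsion and $K'$-invariants, because both are defined by finitely many equations.

## 4. (φ, Γ)-modules

We recall Breuil's functor [Br], with scalars extended to $k$. Put
$$\ell(n)=n_{12}+n_{23},\qquad N_1=N(\mathbf Z_p)\cap\ker\ell,\qquad \xi(a)=\mathrm{diag}(a^2,a,1).$$
For a representation $\sigma$ of $G$, the space $\sigma^{N_1}$ is a module over $k[[N(\mathbf Z_p)/N_1]]=k[[X]]$. It carries an action of $\Gamma=\xi(\mathbf Z_p^\times)$ and the operator
$$\Phi=\sum_{n\in N_1/\xi(p)N_1\xi(p)^{-1}}n\,\xi(p),\qquad \Phi X=X^p\Phi .$$
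Call a $\Gamma$-stable finitely generated $k[[X]][\Phi]$-submodule $M$ *admissible* if $M[X]$ is finite-dimensional. Then $M^\vee[1/X]$ is an étale $(\varphi,\Gamma)$-module, on which $\psi$ is dual to $\Phi$. The representation $\mathbb V(\sigma)$ is the inductive limit, over the admissible $M$, of the duals of the associated Galois representations.

**Proposition 1.** *Suppose that $\mathcal W(\sigma)|_\Delta\simeq W\otimes\mathcal Q$, where $W$ is a union of finite-dimensional representations of $\mathrm{Gal}$. Then $\mathbb V(\sigma)$ is a twist of $W$ by a character.*

*Proof.* We ignore twists by fixed characters. Put
$$\tau=H^0_c(\ker\ell,\sigma)=\varinjlim_\Phi\sigma^{N_1}.$$
This is a representation of $P=\mathbf Q_p\rtimes\xi(\mathbf Q_p^\times)$. By transitivity and (1), the pull-back of $\mathcal W(\sigma)|_\Delta$ to $Z$ is $\tau\otimes_R\mathcal O^{++}$, with global sections $\mathfrak m_R\otimes_R\tau$.

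Let $W_0$ be a finite-dimensional representation of $\mathrm{Gal}$, and $D$ its étale $(\varphi,\Gamma)$-module. Put $D^{++}=\{d:\varphi^nd\to0\}$. By almost purity, $W_0\otimes\mathcal Q$ is the sheaf on $Z$ attached to the $R$-module $\varinjlim_\varphi D/D^{++}$. Lemmas 2 and 3 therefore give
$$\mathrm{Hom}_{\mathrm{Gal}}(W_0,W)=\mathrm{Hom}_P(\varinjlim_\varphi D/D^{++},\tau)=\mathrm{Hom}_{X,\Phi,\Gamma}(D/D^{++},\tau).$$

The module $D/D^{++}$ is finitely generated over $k[[X]][\Phi]$ and has finite-dimensional $X$-torsion, so it is finitely presented [Em]. The group $\Gamma$ is topologically finitely generated. Hence the last Hom commutes with the inductive limit defining $\tau$. On the $j$-th term of this limit, $X$ acts as $X^{p^j}$. After linearising, we obtain
$$\mathrm{Hom}_{\mathrm{Gal}}(W_0,W)=\varinjlim_j\mathrm{Hom}_{X,\Phi,\Gamma}(D/D_j,\sigma^{N_1}),\qquad D_j=k[[X]]\,\varphi^j(D^{++}).$$

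The lattices $D_j$ tend to zero. A map $D/D_j\to\sigma^{N_1}$ has admissible image $M$. By the residue pairing, it gives a morphism from $M^\vee[1/X]$ to the dual of $D$. Conversely, such a morphism sends the compact module $M^\vee$ into a lattice, so it comes from a map $D/D_j\to M$ for large $j$. The limit is therefore $\mathrm{Hom}_{\mathrm{Gal}}(W_0,\mathbb V(\sigma))$. All these identifications are natural in $W_0$, and the proposition follows. ∎

## 5. Picard surfaces

### 5.1 A sheaf on Bun₃

Let $\mathrm{Sh}=\varprojlim_{K_p}\mathrm{Sh}_{K_pK^p}$, viewed as a diamond at a place of $F$ above $p$. Let $\mathrm{Sh}\to\mathrm{Fl}$ be the Hodge–Tate period map. We use two known theorems.

**The Igusa stack** ([DHKZ]; see also the axioms in [Ki]). There is a v-stack $\mathrm{Igs}\to\mathrm{Bun}_{\mathbf G}$, with Hecke correspondences away from $p$, and an equivariant isomorphism
$$\mathrm{Sh}=\mathrm{Igs}\times_{\mathrm{Bun}_{\mathbf G}}\mathrm{Fl}.$$
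The absolute Frobenius acts trivially on $\mathrm{Igs}$. So the diagram descends to $B$, and this descent induces the action of the Weil group on cohomology.

**Vanishing at unipotent level** ([CGJ, §4], for Hodge type data split at $p$). Work over a complete algebraically closed extension of $\mathbf Q_p$, and let $J$ be a closed subgroup of $N(\mathbf Z_p)$. The $i$-th direct image of $\mathcal O^+/p$ under $\mathrm{Sh}/J\to|\mathrm{Fl}|/J$ is almost zero on a Schubert cell of dimension $m$, for $i>\dim\mathrm{Fl}-m$. We need only the open cell.

At each of the places $v$ and $v^c$, the Hodge cocharacter is the product of a central cocharacter $\nu$ and a minuscule cocharacter of $G$. The two places give the two opposite minuscule types. The restriction of $r$ at $v^c$ is a twist of the dual of its restriction at $v$. So, exchanging the two places if necessary, we may assume that at $v$ the flag variety is the plane $\mathbb P$ of subbundles $E\subset\mathcal O^3$ of colength one at a point $x\in B$.

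Map $\mathrm{Bun}_3$ to $\mathrm{Bun}_{\mathbf G}$ by taking the trivial torsor in the other factors and twisting by $\mathcal O(1)$ through $\nu$. Let $q:\mathrm{Igs}'\to\mathrm{Bun}_3$ be the pull-back of $\mathrm{Igs}$. Then $\mathrm{Igs}'\times_{\mathrm{Bun}_3}\mathbb P$ is $\mathrm{Sh}$, twisted through $\nu$ by the torsor of isomorphisms $\mathcal O(1)\simeq\mathcal O(x)$. On the open image of $\mathbb P$ in $\mathrm{Bun}_3$, put
$$\mathcal F=(Rq_*\mathcal Q)_{\mathfrak m}.$$

Write a point of $\mathbb P$ as the kernel of a linear form $(\phi_1,\phi_2,\phi_3)$ on the fibre at $x$. The Schubert cells are
$$C_1=\{\phi_1\ne0\},\qquad C_2=\{\phi_1=0,\ \phi_2\ne0\},\qquad C_3=\{\phi_1=\phi_2=0\}.$$

**Proposition 2.** *The complex $\mathcal F$ is a torsion sheaf in degree zero, with the following properties.*

*a) The cohomology of $\mathcal F$ on the fibres of $\mathbb P\to B$ is $V\otimes_{\mathbb T}\Pi\otimes\mathcal Q\,[-2]$. Here $V$ is a twist of the restriction of $r$ at $v$ by a character with values in $\mathbb T^\times$.*

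*Let $J\subset N$ be compact, and let $\chi$ be a continuous character of $J$ with values in $1+\mathcal O^{++}$.*

*b) If $J$ fixes a geometric point $z$ of $C_1$, then $H^i(J,\mathcal F_z\otimes\chi)=0$ for $i>0$.*

*c) $H^i([\mathbb P/J],\mathcal F_{C_1}\otimes\chi)=0$ for $i>2$.*

*Proof.* Part a) follows from the primitive comparison theorem [Sc1, Theorem 1.3], from (H1) and (H2), and from the fact that the centre acts through $\mathbb T$.

For the rest we may work over a geometric point of $B$. Conjugating by a diagonal element, we may assume $J\subset N(\mathbf Z_p)$. The sheaf $\mathcal Q\otimes\chi$ is a union of successive extensions of sheaves $\mathcal O^{++}/\varpi^\epsilon\mathcal O^{++}$ with trivial twist. For $\varpi=p^\flat$ and $\epsilon=p^{-j}$, a power of Frobenius identifies these with $\mathcal O^+/p$, up to almost isomorphism. So the vanishing theorem applies to $\mathcal Q\otimes\chi$.

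Take $J=1$, and move any given point into $C_1$ by an element of $G$. This shows that $\mathcal F$ lies in degree zero. For general $J$, the vanishing theorem gives b). It also gives c), because $|\mathbb P|/J$ is a spectral space of dimension at most 2, hence of cohomological dimension at most 2. ∎

### 5.2 The three cells

Put $\mathcal W=\mathcal W(\Pi)$. Let $\mathrm{Div}^2$ be the space of divisors of degree two. We denote pull-backs by displaying the variables, as in $V_x$ or $\mathcal W(x_1,x_2)$.

**Proposition 3.** *On $B^3$, with coordinates $(x;x_1,x_2)$, there are exact sequences of torsion sheaves, equivariant for the Hecke algebra and for $G'$:*
$$0\to\mathcal K\to V_x\otimes_{\mathbb T}\mathcal W(x_1,x_2)\xrightarrow{\ b\ }\mathcal C,\tag{2}$$
$$\mathcal W_1(x+x_1,x_2)\xrightarrow{\ a\ }\mathcal K\xrightarrow{\ c\ }\mathcal D\to0 .\tag{3}$$
*They have the following properties.*

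*a) $\mathcal W_1$ is a sheaf on $\mathrm{Div}^2\times B$.*

*b) $\mathcal D$ is supported on $x=x_1$. There it equals $\mathcal W_2(x+x_2)\otimes\mathfrak o_x$, for a sheaf $\mathcal W_2$ on $\mathrm{Div}^2$ and a rank one local system $\mathfrak o$ on $B$. Outside $x=x_1$, the map $a$ is bijective and $b$ is surjective.*

*c) $\mathcal C$ is supported on $x=x_2$. There it is obtained from a sheaf $\mathcal N(x_1)$ by two twists: by a rank one local system in $x$, and by the torsor of isomorphisms $\mathcal O(-1)\simeq\mathcal O(-x)$, acting through the centre of $G$.*

*Proof.* Consider the plane of subbundles $E\subset E_0=L_1\oplus L_2\oplus L_3$ of colength one at $x$. For a locally closed union $Y$ of cells, put
$$A(Y)=R\Gamma_c\big(N,R\Gamma(\mathbb P,\mathcal F_Y)\otimes\chi\big).$$
By Proposition 2 a), $H^2A(\mathbb P)=V_x\otimes_{\mathbb T}\mathcal W(x_1,x_2)$. We examine the cells in turn.

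*The cell $C_1$.* Here $E$ is an extension of $L_2\oplus L_3$ by $L_1(-x)$. Conversely, push out such an extension along $L_1(-x)\to L_1$. The result splits locally, and its splittings form a torsor under $N^r$. Therefore
$$C_1/N^r=\mathcal E_1:=\mathcal Ext^1(L_2\oplus L_3,L_1(-x)).$$
We have $L_1(-x)=L_2\otimes\omega(-x-x_1)$. So the space $\mathcal E_1$, its map to $\mathrm{Bun}_3$ and its action of $N_{23}$ depend only on $x+x_1$ and $x_2$.

The same holds for the twist by $\chi|_{N^r}$. Indeed, restrict the extension to $L_2$ and push it out to $L_2\otimes\omega$. Its splittings form a torsor under $BC(\omega)$, and the twist is induced from this torsor by $e$. Write $\mathcal F_e$ for the twisted sheaf.

We claim that
$$A(C_1)=R\Gamma_c\big(N_{23},R\Gamma_c(\mathcal E_1,\mathcal F_e)\otimes\chi\big).\tag{4}$$
Put $N_j=\xi(p)^{-j}N(\mathbf Z_p)\xi(p)^j$. Normalise $\phi_1=1$, and let $U_j\subset C_1$ be the open polydisc
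$$|\phi_2|<|p|^{-j-1/2},\qquad|\phi_3|<|p|^{-2j-1/2}.$$
It is stable under $N_j$, and disjoint from its translates by $N^r-N_j$. So the spaces $U_j/(N^r\cap N_j)$ are open in $\mathcal E_1$ and exhaust it. Corestriction along $N^r$ corresponds to extension by zero. Both sides of (4) are thus $\varinjlim_jR\Gamma([\mathbb P/N_j],\mathcal F_{U_j}\otimes\chi)$.

We put $\mathcal W_1=H^2A(C_1)$. By (4), it is pulled back from $\mathrm{Div}^2\times B$. Proposition 2 c) gives $H^3A(C_1)=0$.

*The cell $C_2$.* Here $E=L_1\oplus E'$, where $E'$ is an extension of $L_3$ by $L_2(-x)$. As before,
$$C_2/N_{23}=\mathcal E_2:=\mathcal Ext^1(L_3,L_2(-x)).$$
The group $N^r$ fixes $C_2$ pointwise. It acts on $\mathcal F$ through the larger group $\mathcal Hom(E',L_1)$ of automorphisms of $E$. This group is an extension
$$0\to N_{13}\to\mathcal Hom(E',L_1)\to\mathcal H\to0,\qquad\mathcal H=BC(\omega(x-x_1)).$$
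The transposition $(12)$ carries $C_2$ into $C_1$ and $N_{13}$ to $N_{23}$. By Proposition 2 b), the complex $R\Gamma_c(N_{13},\mathcal F)$ is therefore a single sheaf $\mathcal V$, in degree zero. It carries an action of $\mathcal H$ extending that of $N_{12}$.

The character $\chi|_{N_{12}}$ comes from $\mathcal H^\vee$ exactly when the inclusion $\omega(-x_1)\to\omega$ extends to $\omega(x-x_1)$, that is, when $x=x_1$. By Lemma 5, $A(C_2)$ vanishes outside $x=x_1$.

On $x=x_1$ we have $\mathcal H=BC(\omega)$. Lemma 5 and the argument used for (4) give
$$A(C_2)=R\Gamma_c\big(\mathcal E_2,(\mathcal V_{e^{-1}})_e\big)\otimes\mathfrak o(N_{12})[-1].$$
The outer subscript $e$ denotes the twist obtained by pushing out $E'$ along $L_2(-x)\to\omega$. Now
$$L_1=\omega^2(-x-x_2),\qquad L_2(-x)=\omega(-x-x_2).$$
So everything in this formula, except $\mathfrak o_x=\mathfrak o(N_{12})$, depends only on $x+x_2$. We put $\mathcal D=H^2A(C_2)$.

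*The cell $C_3$.* Here $E=L_1\oplus L_2\oplus L_3(-x)$. The group $N^c$ acts through
$$\mathcal H=\mathcal Hom(L_3(-x),L_1\oplus L_2),$$
which is locally $BC(\omega)^2$. By Lemma 5, $A(C_3)$ vanishes outside $x=x_2$.

On $x=x_2$ we have $E=(\omega^2(-x_1)\oplus\omega\oplus\mathcal O)\otimes\mathcal O(-x)$, and $\mathcal H=BC(\omega^2(-x_1))\times BC(\omega)$. With $\lambda=(1,e^{-1})$, Lemma 5 gives
$$A(C_3)=R\Gamma_c\big(N_{12},(\mathcal F_E)_\lambda\otimes\chi\big)\otimes\mathfrak o(N^c)[-2].$$
In particular $H^1A(C_3)=0$. We put $\mathcal C=H^2A(C_3)$. The variable $x$ enters only through the factor $\mathcal O(-x)$ of $E$ and through $\mathfrak o(N^c)$, which is a product of rank one local systems in $x$ and in $x_1$. Replacing $\mathcal O(-x)$ by $\mathcal O(-1)$ defines $\mathcal N$, and gives c).

Finally put $\mathcal K=H^2A(C_1\cup C_2)$. The two excision triangles give (2) and (3), since $H^1A(C_3)=0$ and $H^3A(C_1)=0$. Outside $x=x_1$ we have $A(C_1\cup C_2)=A(C_1)$, which gives the last assertion of b). ∎

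### 5.3 Non-vanishing

**Proposition 4.** *The sheaf $\mathcal N$ is not zero.*

*Proof.* Work over a geometric point $x$, and let $\infty$ be the point $C_3$. Let $\mathrm{Sh}_\infty$ be the fibre of $\mathrm{Sh}$ above it. We first show that $N^c$ acts non-trivially on $\mathcal F_\infty$.

Let $\Omega$ be the space of global 2-forms of arbitrary level $K_pK^p$, over the untilt defined by $x$, whose Hecke eigenvalues lift $\mathfrak m$. By (H1), the eigensystem $\mathfrak m$ lifts to characteristic zero. The three Hodge types occur equally often in the corresponding part of $H^2$ [HT, VI.2]. So $\Omega\ne0$. The group $N^c$ acts non-trivially on $\Omega$. Otherwise $SL(3,\mathbf Q_p)$ would act trivially, and strong approximation would make $\bar\rho$ reducible.

The canonical bundle of $\mathrm{Sh}$ is the pull-back of an equivariant line bundle on $\mathbb P$ [CS, Theorem 2.1.3]. Restriction th-erefore gives a map $\Omega\to\mathcal O(\mathrm{Sh}_\infty)$, equivariant for $N$ and for the Hecke algebra.

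This map is injective. The ordinary locus of $\mathrm{Sh}_K$ is open, meets every connected component, and maps continuously to the finite set $K_p\backslash\mathbb P(\mathbf Q_p)$ (see [CS, §4]). The group $SL(3,\mathbf Q_p)$ preserves the connected components of $\mathrm{Sh}$ and is transitive on $\mathbb P(\mathbf Q_p)$. So the image of $\mathrm{Sh}_\infty$ contains a non-empty open subset of every component of $\mathrm{Sh}_K$.

Let $\Omega^\circ$ be the lattice of forms which are integral on $\mathrm{Sh}_\infty$. Then $\Omega^\circ/p$ embeds in $\mathcal F_\infty$, up to almost isomorphism. If $N^c$ acted trivially on $\mathcal F_\infty$, every $n\in N^c$ would be congruent to 1 modulo $p^{1/2}$ on $\Omega^\circ$. Each $n$ is a $p^j$-th power for all $j$, so $n$ would act trivially on $\Omega$. This is a contradiction.

By Lemma 5, $\mathcal F_\infty$ thus has a non-zero stalk at a non-trivial character of $\mathcal H$. The group $GL(2,\mathbf Q_p)$ permutes these characters transitively. So the stalk $\mathcal V=(\mathcal F_\infty)_\lambda$ which defines $\mathcal N$ is non-zero.

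Let $J\subset N_{12}$ be a compact subgroup. Then $\mathcal V$ is a filtered colimit of $J$-stable direct summands of $\mathcal F_\infty$. A permutation matrix carries $\infty$ into $C_1$ and $N_{12}$ to $N_{23}$. So Proposition 2 b) gives $H^1(J,\mathcal V\otimes\chi)=0$ for all $\chi$. Taking $\chi=1$ shows that $N_{12}$ acts non-trivially on $\mathcal V$. By Lemma 6, the complex $R\Gamma_c(N_{12},\mathcal V\otimes\chi)$ is non-zero for some $\chi\ne1$. It lies in degree zero, and it is a fibre of $\mathcal N$. ∎

## 6. The representation π

We prove Theorem 2. Tensor products involving $V$ or $V'$ are over $\mathbb T$, and bars denote reduction modulo $\mathfrak m$.

**Lemma 7.** *There are a twist $V'$ of the restriction of $r$ at $v^c$ and a non-zero torsion $\mathbb T$-module $M_\Pi$ such that, outside the diagonal,*
$$\mathcal W\simeq\mathcal L:=(V\boxtimes V')\otimes M_\Pi\otimes\mathcal Q .$$

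*Proof.* For distinct $x,y,z$, Proposition 3 gives isomorphisms
$$V_x\otimes\mathcal W(y,z)\simeq\mathcal W_1(x+y,z)\simeq V_y\otimes\mathcal W(x,z).\tag{5}$$
By Lemma 4, there is a sheaf $\mathcal W_0$ on $B$ such that $\mathcal W(y,z)=V_y\otimes\mathcal W_0(z)$ for $y\ne z$.

Now use the place $v^c$. The representation $\Pi$ is the same, and the minuscule type is the opposite one. Let $\theta$ be the automorphism of $G$ which preserves $N$ and the diagonal torus and exchanges $n_{12}$ with $n_{23}$. All of §5 applies at $v^c$ to $\Pi^\theta$. The sheaf $\mathcal W(\Pi^\theta)$ is obtained from $\mathcal W$ by exchanging the variables and twisting each by a character. So, for $y\ne z$, the sheaf $\mathcal W(y,z)$ is also of type $V'$ in the variable $z$, for a suitable twist $V'$.

Lemma 4 now shows that $\mathcal W_0$ is of type $V'$ over $\mathrm{Spd}\,k$. Lemma 2 gives $\mathcal W_0=V'\otimes M_\Pi\otimes\mathcal Q$. Finally, $b$ is surjective on $x=x_2\ne x_1$, so Proposition 4 gives $M_\Pi\ne0$. ∎

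By Lemmas 2 and 3, the isomorphism (5) has the form
$$s=\mathrm{swap}\otimes1\otimes\varepsilon\quad\text{on}\quad V\otimes V\otimes V'\otimes M_\Pi,$$
where $\varepsilon$ is an automorphism of $M_\Pi$. Since (5) is an involution, $\varepsilon^2=1$.

**Lemma 8.** *1) The isomorphism of Lemma 7 extends to an injection $\mathcal W\subset\mathcal L$ on $B^2$. For $y\ne x$, the map $s$ identifies the kernel of*
$$b:V_x\otimes\mathcal L(y,x)\to\mathcal C$$
*with $V_y\otimes\mathcal W(x,x)$.*

*2) On the locus $x=x_1$, put $z=x_2$. The restriction of $1-s$ to $\mathcal K\subset V_x\otimes\mathcal L(x,z)$ factors through $c$. It defines a map on all of $B^2$:*
$$u_x:\mathcal W_2(x+z)\otimes\mathfrak o_x\to V_x\otimes V_x\otimes V'_z\otimes M_\Pi\otimes\mathcal Q .$$

*Proof.* 1) Let $x,z$ be arbitrary, and let $y$ be different from both. Consider the composite
$$V_y\otimes\mathcal W(x,z)\simeq\mathcal W_1(x+y,z)\xrightarrow{\ a\ }V_x\otimes\mathcal L(y,z)\xrightarrow{\ s\ }V_y\otimes\mathcal L(x,z).$$
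Since $x\ne y$, the middle map is injective with image $\ker b$. By Lemma 3 in the variable $y$, the composite comes from a map $\mathcal W(x,z)\to\mathcal L(x,z)$. For $x\ne z$ this is the map of Lemma 7.

2) The two decompositions of the divisor $x+y$ give two maps $a_x$ and $a_y$ from $\mathcal W_1(x+y,z)$, with values in $V_x\otimes\mathcal L(y,z)$ and $V_y\otimes\mathcal L(x,z)$. We have $a_y=sa_x$ when $x,y,z$ are distinct. By Lemma 3, applied first in $x$ and then in $y$, this holds everywhere. On $x=y$ the two maps coincide, so $(1-s)a=0$. The assertion follows from (3). ∎

Put $\bar M=M_\Pi[\mathfrak m]$, and restrict $b$ to the $\mathfrak m$-torsion. The centre of $G$ acts on it by a character $\zeta$. By Proposition 3 c), on $x=x_2$ the map $b$ takes its values in $\mathcal N_\zeta(x_1)\otimes\delta_x$. Here $\mathcal N_\zeta$ is the $\zeta$-eigensheaf and $\delta$ is a character of $\mathrm{Gal}$.

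Write $y=x_1$, and apply Lemma 3 in the variable $x\ne y$. Since $\bar V$ and $\bar V'$ are irreducible, the space $\mathrm{Hom}_{\mathrm{Gal}}(\bar V\otimes\bar V',\delta)$ has dimension at most one. Let $t$ span it. We obtain
$$b=t\otimes f,\qquad f:\bar V_y\otimes\bar M\otimes\mathcal Q\to\mathcal N_\zeta(y),\tag{6}$$
where $t$ pairs $\bar V_x$ with $\bar V'_x$. If $t=0$, we take $f=0$. By the second part of Lemma 3, formula (6) also holds on $x=y$, on the subsheaf $\bar V_x\otimes\mathcal W[\mathfrak m](x,x)$. By Lemma 8,
$$\ker t\otimes\bar M\otimes\mathcal Q\ \subset\ \mathcal W(x,x).\tag{7}$$

The next proposition is the step which removes the ninth dimension.

**Proposition 5.** *The map $f$ is injective.*

*Proof.* The sheaf $\mathcal W_2(x+z)$ is symmetric in $x$ and $z$. So we may compose the map $c$, formed with the point $x$, with the map $u_z$, formed with the point $z$. For $x\ne z$, the sheaf $\mathcal K(x;x,z)$ is all of $V_x\otimes\mathcal L(x,z)$. On the $\mathfrak m$-torsion we obtain
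$$\Theta=u_z\circ c:\ \bar V_x\otimes\bar V_x\otimes\bar V'_z\otimes\mathfrak o_x^{-1}\otimes\bar M\otimes\mathcal Q\ \to\ \bar V_z\otimes\bar V_z\otimes\bar V'_x\otimes\mathfrak o_z^{-1}\otimes\bar M\otimes\mathcal Q .$$
By Lemmas 2 and 3, $\Theta$ comes from a $\mathrm{Gal}\times\mathrm{Gal}$-equivariant linear map, and hence extends to $B^2$. By the second part of Lemma 3, this extension agrees with $u_z\circ c$ on $\mathcal K[\mathfrak m]$, including on the diagonal. On the diagonal, $u_z=u_x$. Therefore
$$\Theta=1-s\quad\text{on}\quad\mathcal K[\mathfrak m](x;x,x).\tag{8}$$

Suppose that $f$ is not injective at a geometric point $y=\mathrm{Spa}\,C$. By Lemma 8, the kernel of $b$ at a point $x\ne y$ is stable under $\mathrm{End}(\bar V_y)$. So the kernel of $f$ has the form $\bar V_y\otimes M_0$, where $M_0$ is a non-zero submodule of $\bar M\otimes\mathcal Q(C)$. Choose $m\ne0$ in $M_0$, and work at the point $(y;y,y)$.

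Let $w,w'\in\bar V$ and $\lambda\in\bar V'$ satisfy $t(w'\otimes\lambda)=0$. By (7), the vector $w\otimes w'\otimes\lambda\otimes m$ belongs to $V\otimes\mathcal W$. By (6) it is killed by $b$, so it belongs to $\mathcal K$. Then (8) gives
$$\Theta(w\otimes w'\otimes\lambda\otimes m)=w\otimes w'\otimes\lambda\otimes m-w'\otimes w\otimes\lambda\otimes\varepsilon m .\tag{9}$$

The irreducible representation $\bar V$ is induced from a character of the unramified cubic extension of $\mathbf Q_p$. So a Frobenius element $g$ has three distinct eigenvalues on $\bar V$. Choose an eigenvector $\lambda\in\bar V'$ of $g$, with eigenvalue $\beta$. Its orthogonal is $g$-stable and non-zero, so it contains an eigenvector $w'$, with eigenvalue $\alpha'$. Let $w_1,w_2$ be eigenvectors for the two other eigenvalues $\alpha_1,\alpha_2$.

Let $g$ act through the copy of $\mathrm{Gal}$ attached to the variable $z$, and take $w=w_i$ in (9). The argument of $\Theta$ is an eigenvector with eigenvalue $\beta$. The right side is non-zero, and is an eigenvector with eigenvalue $\alpha_i\alpha'\,\mathfrak o(g)^{-1}$. Since $\Theta$ is equivariant, $\alpha_1=\alpha_2$. This is a contradiction. ∎

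*Proof of Theorem 2.* Since $\bar M\ne0$, Proposition 5 gives $t\ne0$. So $\bar V'\simeq\bar V^\vee\otimes\delta$, and $t$ is the trace pairing. By (6), Proposition 5 and Lemma 8, the inclusion (7) is an equality on the $\mathfrak m$-torsion. Together with Lemma 7, this gives the exact sequence of Theorem 2 for $\Pi[\mathfrak m]$, with multiplicity space $\bar M$.

The group $G'$ commutes with all our constructions and acts smoothly on $\bar M$. Taking $K'$-invariants gives the theorem with $M=\bar M^{K'}$. This space is non-zero because $K'$ is a pro-$p$ group. ∎

By Theorem 2,
$$\mathcal W(\pi)|_\Delta=\mathrm{ad}^0(\bar\rho)\otimes\delta\otimes M\otimes\mathcal Q .$$
Proposition 1 then gives the formula for $\mathbb V(\pi)$ in Theorem 1.

Let $\kappa$ be an unramified character of order 3. We have $\bar\rho\otimes\kappa\simeq\bar\rho$, so every sum of copies of a twist of $\bar\rho\otimes\Lambda^2\bar\rho$ is invariant under twisting by $\kappa$. But in the Grothendieck group,
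$$[\mathrm{ad}^0\bar\rho\otimes\kappa]-[\mathrm{ad}^0\bar\rho]=[1]-[\kappa]\ne0 .$$
So no non-zero finite sum of copies of a twist of $\mathrm{ad}^0\bar\rho$ has this invariance. The proof of Theorem 1 is complete.
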